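\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\ranking}{\textsf{Ranking}\xspace}
\newcommand{\rdo}{\textsf{RDO}\xspace}
\newcommand{\mrg}{\textsf{MRG}\xspace}
\newcommand{\qr}{\textsf{Quadratic Ranking}\xspace}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\title{Randomized Greedy Matching Beyond $0.6$ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the oblivious matching problem, an algorithm orders the pairs of vertices without seeing the edges and then matches greedily. For general graphs, Tang, Wu and Zhang (JACM 2023) obtained the ratios $0.531$ in the unweighted case and $0.501$ in the edge-weighted case. Derakhshan and Yu (2026) have since raised the first to $0.560$.

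We prove that \ranking is $0.604$-approximate on general graphs. The main new tool is a measure-preserving map that shifts ranks along an alternating path. It bounds the probability that inserting one endpoint of an edge unmatches the other. We also show that the \textsf{Random Decision Order} algorithm of Tang et al.\ is at most $0.595$-approximate, and hence strictly worse than \ranking.

For edge-weighted general graphs we obtain the ratio $0.542$, which carries over to stochastic probing with arbitrary correlations. None of the proofs is computer-assisted.
\end{abstract}

\section{Introduction}

Suppose we know the vertices of a graph $G=(V,E)$ but not its edges. We may probe a pair of unmatched vertices, and if the pair is an edge we must add it to our matching. In the \emph{oblivious matching} problem~\cite{GT12,CCWZ18} the order of the probes is chosen in advance, possibly at random. An algorithm is $r$-approximate if, on every graph, the expected size of its matching is at least $r$ times the maximum. In the edge-weighted version each pair has a known nonnegative weight, and size is replaced by total weight.

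Probing by decreasing weight gives the ratio $1/2$, which is optimal without randomization. On bipartite graphs randomized algorithms reach almost $0.7$. Their analyses use the fact that inserting a vertex never harms its neighbors. Odd cycles destroy this property, and the guarantees known for general graphs are much weaker.

\subsection{Prior Works}

A uniformly random order of the pairs does not beat $1/2$~\cite{DF91}. Aronson et al.~\cite{ADFS95} showed that \textsf{Modified Randomized Greedy} (\mrg) does. In \mrg the vertices act in random order and each picks a random free neighbor. Tang, Wu and Zhang~\cite{TWZ23} proved the ratio $0.531$ for \mrg. Their proof applies even to \textsf{Random Decision Order} (\rdo), in which each vertex picks according to an arbitrary fixed preference list. They also gave a $0.501$-approximate algorithm for edge-weighted graphs.

\ranking~\cite{KVV90} uses one random permutation both as the order of action and as the preference list of every vertex. Its guarantee on general graphs has been raised from $0.523$~\cite{CCWZ18} to $0.526$~\cite{CCW18}, then to $0.5469$ by Derakhshan, Roghani, Saneian and Yu~\cite{DRSY26}, and then to $0.560$ by Derakhshan and Yu~\cite{DY26}. We know of no improvement on the edge-weighted bound of~\cite{TWZ23}.

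\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
General graphs & Tang et al.~\cite{TWZ23} & Previous best & This paper\\ \hline
Unweighted & $0.531$ & $0.560$~\cite{DY26} & $\mathbf{0.604}$\\ \hline
Edge-weighted & $0.501$ & $0.501$~\cite{TWZ23} & $\mathbf{0.542}$\\ \hline
Upper bound for \rdo & $0.625$ & $0.625$~\cite{TWZ23} & $\mathbf{0.595}$\\ \hline
\end{tabular}
\caption{Approximation ratios for oblivious matching.}
\end{table}

\subsection{Our Contributions}

\begin{theorem}\label{th:unweighted}
On general graphs, the approximation ratio of \ranking is at least $\frac{377}{1080}+\frac12\ln\frac53>0.604$.
\end{theorem}

No analysis of \rdo can give this ratio, as we show in Appendix~\ref{app:hardness}.

\begin{theorem}\label{th:rdo}
On general graphs, the approximation ratio of \rdo is less than $0.595$.
\end{theorem}

\paragraph{Extension to Edge-weighted Case.}
Huang, Sun, Wu and Zhao~\cite{HSWZ25} introduced \qr for bipartite graphs. It multiplies the weight of each pair by a random factor for each endpoint, and probes in decreasing order of the product. We run it on general graphs.

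\begin{theorem}\label{th:weighted}
With factors uniform on $[\frac12,1]$, \qr is $0.542$-approximate on edge-weighted general graphs.
\end{theorem}

Taking $w_{uv}=w_u+w_v$, this also improves the ratio $0.5015$ for vertex-weighted graphs~\cite{CCW18}.

\paragraph{Extension to Stochastic Probing.}
As noted in~\cite{TWZ23}, a guarantee for every graph can be averaged over any distribution of graphs.

\begin{corollary}
Stochastic probing on general graphs admits the ratio $0.604$ without weights and $0.542$ with edge weights, under arbitrary correlations between the edges.
\end{corollary}

For comparison, algorithms that use known and independent edge probabilities were shown to achieve $0.573$ without weights~\cite{CTT12} and $0.535$ with weights~\cite{FTWWZ21,MM24}.

\subsection{Our Techniques}

We use the randomized primal-dual method~\cite{DJK13}. The two ends of each matched edge share its weight, and we bound from below the expected total gain of the ends of a fixed edge $(u,v)$. Call the partner of $u$ in $G-v$ its \emph{offer}, and likewise for $v$. Our lower bound is a sum of two terms, one for each offer, so that each term can be integrated separately. Tracking both offers is standard for bipartite graphs~\cite{HTWZ19,HSWZ25,PT26}, and our two terms play the role of the flow certificate in~\cite{PT26}. Unlike~\cite{HKTWZZ20,TWZ23,DY26}, we pay no compensation to third vertices.

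\paragraph{Unweighted General Graphs.}
We take two ideas from~\cite{DRSY26}. First, a vertex with a \emph{backup} for its offer stays matched when another vertex is inserted. Second, if there is no backup, then the rank of the offer can be raised without changing the matching.

These facts leave open the possibility that $v$ loses its offer whenever it has no backup and $u$ has the smaller rank. Our Sweeping Lemma (Lemma~\ref{lem:sweep}) rules this out. We sweep a threshold upwards through the ranks and raise the offer of $v$ at the same speed. When the threshold meets a vertex through which $u$ would destroy that offer, we shift ranks along the alternating path responsible. The process is injective and preserves volume, and it ends in outcomes where $v$ is matched.

\paragraph{Weighted General Graphs.}
Here a backup can be too light to help. But if it is light, then the factor of the offer can be resampled down to $\frac12$. So either the offer is heavy, or it often comes too late to prevent $u$ and $v$ from matching each other.

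\subsection{Other Related Works}

On bipartite graphs \ranking is $0.696$-approximate~\cite{MY11}, and Peng and Tang~\cite{PT26} recently obtained $0.698$, even with edge weights. No oblivious algorithm exceeds $0.7583$~\cite{HSWZ25}. The fully online model~\cite{HKTWZZ20,DY26} presents the same difficulty with odd cycles, under an adversarial order of decisions.

\section{Preliminaries}\label{sec:prelim}

Theorems~\ref{th:unweighted} and~\ref{th:weighted} concern the same algorithm.

\begin{quote}
\textbf{Algorithm.} Each vertex $p$ draws an independent uniform \emph{rank} $y_p\in[0,1]$ and sets its \emph{factor} $t_p=1-y_p/2$. Pairs $(p,q)$ are probed in decreasing order of their \emph{priority} $w_{pq}t_pt_q$.
\end{quote}

We may assume that all weights are positive, and we ignore ties, which have probability zero. For a subgraph $H$, let $M(H)$ be the greedy matching of $H$ under the same order. We write $[s]^+=\max\{s,0\}$.

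\begin{lemma}[Gain Sharing]\label{lem:dual}
Split the weight of each edge of $M(G)$ into nonnegative gains for its endpoints, and let $\alpha_p$ be the gain of $p$ (zero if $p$ is unmatched). If $\E[\alpha_u+\alpha_v]\ge r\,w_{uv}$ for all $(u,v)\in E$, then the algorithm is $r$-approximate.
\end{lemma}
\begin{proof}
Sum the hypothesis over the edges of an optimal matching.
\end{proof}

We use two simple properties of greedy matchings without comment. The runs on $H$ and $H-p$ agree until $p$ is matched. If $(p,q)\in M(H)$, then $M(H)=\{(p,q)\}\cup M(H-p-q)$.

\begin{definition}[Backup~\cite{DRSY26}]
If $p$ is matched to $z$ in $M(H)$, the \emph{backup} of $p$ in $H$ is its partner in $M(H-z)$, if it has one.
\end{definition}

The remaining statements of this section are known in various forms~\cite{TWZ23,DRSY26,DY26}. Appendix~\ref{app:prelim} contains short proofs.

\begin{lemma}[Alternating Path]\label{lem:path}
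The symmetric difference of $M(H)$ and $M(H-p_0)$ is a path $p_0,p_1,\dots,p_k$, where $k\ge0$. Its edges alternate between the two matchings and appear in probing order. For even $i\ge2$, the partner of $p_i$ in $M(H)$ is its backup in $H-p_0$, and $p_i$ is unmatched in $M(H)$ if there is no such backup.
\end{lemma}

Thus, when a vertex is inserted, every matched vertex either is matched no later than before or falls back to its backup, if any.

\subsection{Unweighted Graphs}

With unit weights, the edges at any vertex are probed in increasing rank of the other endpoint. In particular, the path in Lemma~\ref{lem:path} satisfies
\begin{equation}\label{eq:increasing}
y_{p_i}<y_{p_{i+2}}\qquad\text{for all } i.
\end{equation}
Let $m_H(p)$ be the rank of the partner of $p$ in $M(H)$, or $\infty$ if $p$ is unmatched. An edge \emph{blocks} a matching if each endpoint has smaller rank than the partner of the other, where a missing partner has rank $\infty$.

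\begin{fact}[Stability]\label{fact:stable}
$M(H)$ is the only matching of $H$ with no blocking edge, and it is the output of \ranking. The partner of $p$ in $M(H)$ is its neighbor $d$ of least rank with $m_{H-p}(d)>y_p$, and $p$ is unmatched if there is no such neighbor.
\end{fact}

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $(p,z)\in M(H)$. Then $p$ has no backup in $H$ if and only if $m_H(d)<y_p$ for every neighbor $d\ne z$ of $p$ in $H$. In that case, raising $y_z$ leaves $M(H)$ unchanged, and $p$ still has no backup.
\end{lemma}

\section{Unweighted General Graphs}\label{sec:unweighted}

\paragraph{Gain Sharing.}
We use a rule of the form introduced in~\cite{HTWZ19}. A vertex of rank $t$ whose partner has rank $a$ gains
\[
g(t,a)=\frac12+\frac{\min\{t,\frac12\}-\min\{a,\frac12\}}{3}.
\]
Note that $g(t,a)+g(a,t)=1$ and that $g$ is non-increasing in $a$. Fix an edge $(u,v)$.

\begin{definition}[Offer, Fragile]
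The \emph{offer} of $u$ is its partner in $M(G-v)$. We call $u$ \emph{fragile} if it has an offer but no backup in $G-v$. The same terms apply to $v$, with $G-u$ in place of $G-v$. We write $a=m_{G-v}(u)$ and $b=m_{G-u}(v)$.
\end{definition}

The value $a$ and the fragility of $u$ do not depend on $y_v$, and symmetrically for $v$. Conditioning on the identity of the offer and on all other ranks, Lemma~\ref{lem:mono} gives the following.

\begin{fact}\label{fact:uniform}
Given $y_v$ and given that $v$ is fragile, the distribution of $b$ is a mixture of uniform distributions on intervals $[L,1]$. The same holds for $u$ and $a$.
\end{fact}

In Sections~\ref{sec:sweep} and~\ref{sec:separate} we fix $y_u=x<y=y_v$, and probabilities are over the other ranks. We say that $v$ is \emph{lost} if it has an offer but is unmatched in $M(G)$.

\begin{lemma}\label{lem:basic}
\textup{(i)} If $a>y$ and $b>x$, then $(u,v)\in M(G)$.
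\textup{(ii)} If $a>y$ and $b<x$, then $v$ is matched to its offer.
\textup{(iii)} If $v$ is lost, then $v$ is fragile, $a<y$, and $u$ is matched to its offer.
\textup{(iv)} We always have $m_G(u)\le a$.
\end{lemma}
\begin{proof}
Consider the first edge of $M(G)$ that meets $\{u,v\}$. Either it is $(u,v)$, and then $a>y$ and $b>x$; or it joins $u$ to its offer, and $a<y$; or it joins $v$ to its offer, and $b<x$. With Lemma~\ref{lem:path} this gives (i)--(iii). If (iv) failed, then $u$ would have an even position on the alternating path that starts at $v$. Then~\eqref{eq:increasing} would give $y<x$.
\end{proof}

\subsection{The Probability of Losing an Offer}\label{sec:sweep}

\begin{lemma}[Sweeping]\label{lem:sweep}
$\Pr[v\text{ is lost}]\le\Pr[v\text{ is fragile and }b>1-y]$.
\end{lemma}

Let $H=G-u$. If $v$ is lost, then $M(G)$ and $M(H)$ differ in a path
\[
u=v_0,\ z_1,\ v_1,\ z_2,\ \dots,\ z_j,\ v_j=v,
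\]
with $(v_{i-1},z_i)\in M(G)$ and $(z_i,v_i)\in M(H)$. By~\eqref{eq:increasing} the ranks of the $v_i$ increase. So do the ranks $a=r_1<\dots<r_j=b$ of the $z_i$.

We will need to recover this path after changing the ranks. For this purpose, define the \emph{level} of a vertex $z$ matched in $M(H)$ as
\[
\lambda(z)=\max\{m_H(d): d\text{ is a neighbor of }z\text{ in }H,\ y_d<m_H(z)\},
\]
where the empty maximum is $0$. Since no edge blocks $M(H)$, we have $\lambda(z)<y_z$.

\begin{lemma}[Shift]\label{lem:shift}
Suppose $v$ is lost, and let $r_{j+1}>r_j$. Raise the rank of $z_i$ from $r_i$ to $r_{i+1}$ for every $1\le i\le j$. Then $M(H)$ is unchanged and $v$ is still fragile. The new levels satisfy $\lambda(z_1)<r_1$, and $\lambda(z_i)=r_i$ for $2\le i\le j$.
\end{lemma}
\begin{proof}
Unprimed symbols refer to the old ranks. Let $y'$ be the new ranks, and let $m'(p)$ be the new rank of the partner of $p$ in the old matching $M(H)$. Then $m'(p)=m_H(p)$ unless $p$ is some $v_i$, and
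\begin{equation}\label{eq:dominated}
m'(p)\le m_G(p)\qquad\text{for all vertices $p$ of $H$ other than } z_1,\dots,z_j.
\end{equation}

Suppose an edge blocks $M(H)$ under $y'$. It did not block before and no rank has decreased, so the partner of one endpoint was raised. Hence the edge is $(v_i,q)$ for some $i\ge1$, with $y'_q<m'(v_i)=r_{i+1}$ and $y_{v_i}<m'(q)$. If $q=z_k$, the first inequality gives $k<i$ and the second gives $i<k$. Otherwise~\eqref{eq:dominated} shows that $(v_i,q)$ blocks $M(G)$ under the old ranks. Both cases are impossible, so $M(H)$ is unchanged.

Let $d\neq z_j$ be a neighbor of $v$ in $H$. If $d$ is not one of the $v_i$, then $m'(d)=m_H(d)<y$ by Lemma~\ref{lem:mono}. If it is, then $m'(d)\le m_G(d)<y$, since $(d,v)$ does not block $M(G)$. So $v$ is still fragile.

A vertex $d$ that counts in the new level of $z_i$ also counted in the old one. Therefore $m_H(d)<r_i$. This implies $m'(d)\le r_i$, and $m'(d)<r_1$ when $i=1$. For $i\ge2$ the vertex $v_{i-1}$ counts, and $m'(v_{i-1})=r_i$.
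\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
For $0\le s\le y$, let $S_s$ be the set of rank vectors such that
\[
v\text{ is fragile},\qquad b\le 1-y+s,\qquad\text{and}\qquad v\text{ is not lost or }a>s.
\]
Then $S_0=\{v\text{ fragile},\ b\le1-y\}$, and $S_y=\{v\text{ fragile and not lost}\}$ by Lemma~\ref{lem:basic}(iii). A lost vertex is fragile, so it suffices to prove $\Pr[S_y]\ge\Pr[S_0]$. With $n=|V|$, we show that
\begin{equation}\label{eq:step}
\Pr[S_{s+\epsilon}]\ge\Pr[S_s]-n^2\epsilon^2\qquad\text{whenever } 0\le s<s+\epsilon\le y.
\end{equation}
Summing $N$ such steps with $\epsilon=y/N$ and letting $N\to\infty$ then finishes the proof.

Let $I=(s,s+\epsilon]$. Discard from $S_s$ the vectors in which two vertices outside $\{u,v\}$ have ranks in $I$. They have probability at most $n^2\epsilon^2$. Let $z$ be the offer of $v$, and map each remaining vector as follows.
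\begin{itemize}
\item[] \textbf{Type 1:} $v$ is lost, $a\in I$ and $j\ge2$. Apply Lemma~\ref{lem:shift} with $r_{j+1}=b+a-s$.
\item[] \textbf{Type 2:} all other vectors. Raise $y_z$ by $\epsilon$.
\end{itemize}
In both cases $M(H)$ is unchanged, $v$ stays fragile, and $b$ grows by at most $\epsilon$. To see that the image lies in $S_{s+\epsilon}$, suppose that in the image $v$ is lost and the partner of $u$ has rank at most $s+\epsilon$. We derive a contradiction for each type.

\emph{Type 1.} Let $d\neq v$ be the new partner of $u$. Among the vertices outside $\{u,v\}$, only $z_1$ had rank in $I$. Hence all the $z_i$ now have rank above $s+\epsilon$. So $d$ was not moved, and $y_d\le s<a$. Since $u$ is matched to $d$ now but was matched to $z_1$ before, Fact~\ref{fact:stable} shows that $m_H(d)$ has risen from below $x$ to above $x$. Thus $d=v_i$ for some $i\ge1$ with $r_i<x$. But then $y_d>x>r_i>s$, a contradiction.

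\emph{Type 2.} Let $M'$ be the matching $M(G)$ of the image, and let $v_0,z_1,\dots,z_j,v_j$ be its path, so that $z_j=z$. Lower $y_z$ back to its original value $b$. An edge that now blocks $M'$ must be of the form $(z,d)$ with $y_d<y_{v_{j-1}}<y$. We claim that the partner of $d$ in $M'$ has rank at most $\lambda(z)<b$, so that the edge does not block.
\begin{itemize}
\item If $d=v_i$, then $i<j-1$, and this rank is $y_{z_{i+1}}\le y_{z_{j-1}}=m_H(v_{j-1})\le\lambda(z)$.
\item Otherwise $d$ lies in $H$, and this rank is at most $m_H(d)\le\lambda(z)$.
\end{itemize}
Hence $M(G)=M'$ for the original vector too, so $v$ was lost with the same path. If $j=1$, the original vector had $a=b\le s$, and so it was not in $S_s$. If $j\ge2$, it had $a\le s+\epsilon$, and so it was either outside $S_s$ or of Type~1. This is again a contradiction.

Next we check that the map is injective. An image of Type~2 has $y_z-\lambda(z)>\epsilon$, while an image of Type~1 has $y_z-\lambda(z)=r_1-s\le\epsilon$. So the image determines the type, and Type~2 is clearly invertible. For Type~1, start from $z_j=z$. By Lemma~\ref{lem:shift}, as long as the level of $z_i$ exceeds $s+\epsilon$, the vertex $z_{i-1}$ is the one whose rank equals this level, and the procedure stops exactly at $z_1$. This recovers the $z_i$ and $r_2,\dots,r_{j+1}$, and then $r_1=s+r_{j+1}-r_j$.

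Finally, the domain splits into finitely many measurable pieces, on each of which the map is a translation or is
\[
(r_1,\dots,r_j)\mapsto(r_2,\dots,r_j,\ r_j+r_1-s).
\]
Both preserve volume, which proves~\eqref{eq:step}.
\end{proof}

\subsection{Separating the Two Offers}\label{sec:separate}

Let $\phi(x)=\min\{\max\{\frac12,\frac5{12}+x\},\,1-\frac x2\}$ and $\psi(x)=\min\{\frac23,\frac{1+x}{4x}\}$. For $x<y$, define $\xi=\xi(x,y)$ and $\beta=\beta(x,y)$ as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
 & \xi & \beta & \xi+\beta\\ \hline
x<y\le\frac12 & \frac{2-x-y}{3} & \frac16+\frac{2y-x}{3} & \frac56+\frac{y-2x}{3}\\
x\le\frac12<y & \phi(x) & 1-\frac x2-\phi(x) & 1-\frac x2\\
\frac12<x<y & \psi(x) & 0 & \psi(x)
\end{array}
\]
Using $g(t,1)=\frac13+\frac13\min\{t,\frac12\}$, one reads off the following properties.
\begin{itemize}
\item[(P1)] $0\le\beta\le g(y,1)$, and $1-g(x,1)\le\xi+\beta\le1$.
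\item[(P2)] If $y\le\frac12$, then $g(y,0)-\xi\le\beta$.
\item[(P3)] If $y>\frac12$, then $g(y,0)-\xi\le g(y,1)$ and $\xi+\beta\le1-\frac x2$.
\end{itemize}
In the third row of the table, the last inequality follows from $(2x-1)(1-x)\ge0$. Now define one term for each offer:
\[
F(x,y,a)=\begin{cases}g(x,a)&a<y,\\ 1-\beta&y<a\le1,\\ \xi&a=\infty,\end{cases}
\qquad
K(x,y,b)=\begin{cases}g(y,b)-\xi&b<x,\\ \beta&x<b\le1,\\ 0&b=\infty.\end{cases}
\]

\begin{lemma}[Basic Gain]\label{lem:pointwise}
If $v$ is not lost, then $\alpha_u+\alpha_v\ge F+K$. If $v$ is lost, then $\alpha_u\ge F$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:basic}. If $a<y$, then $\alpha_u\ge F$. Unless $v$ is lost, either $b=\infty$ and $K=0$, or $v$ is matched and $\alpha_v\ge g(y,1)\ge K$. If $a>y$ and $b>x$, then the total gain is $1$, while $F\le1-\beta$ and $K\le\beta$. If $a>y$ and $b<x$, then $\alpha_v=K+\xi$. Moreover $\alpha_u\ge F-\xi$, which is trivial for $a=\infty$ and follows from (P1) otherwise.
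\end{proof}

When $v$ is fragile we replace $K$ by
\[
K^*(x,y,b)=\begin{cases}K(x,y,b)-\beta\cdot\ind{b>1-y}&y\le\frac12,\\ \beta-\beta\cdot\ind{b>1-y}&y>\frac12.\end{cases}
\]

\begin{lemma}[Fragile Gain]\label{lem:fragile}
$\E\big[(\alpha_u+\alpha_v-F-K^*)\cdot\ind{v\text{ is fragile}}\big]\ge0$.
\end{lemma}
\begin{proof}
If $y\le\frac12$, then $K\le\beta$ by (P2). So $\alpha_u+\alpha_v\ge F+K-\beta\cdot\ind{v\text{ is lost}}$, and Lemma~\ref{lem:sweep} gives the claim.

Let $y>\frac12$. By Lemma~\ref{lem:sweep} it suffices to show that
\[
D=\alpha_u+\alpha_v+\beta\cdot\ind{v\text{ is lost}}-F-\beta
\]
has nonnegative mean on the event that $v$ is fragile. If $a<y$, or if $a>y$ and $b>x$, then $D\ge0$ as in Lemma~\ref{lem:pointwise}. Suppose $a>y$ and $b<x$, so that $v$ is matched to its offer $z$. If $u$ is matched too, the total gain is at least $g(x,1)+g(y,x)=1$, and again $D\ge0$. If $u$ is unmatched, then $z$ is not adjacent to $u$, as $(u,z)$ would block $M(G)$. Hence $D\ge0$ outside the event
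\[
\mathcal A=\{v\text{ is fragile, its offer $z$ is not adjacent to $u$, and $u$ is unmatched in }M(G-v-z)\}.
\]

We claim that $a=\infty$ on $\mathcal A$. Otherwise the alternating path $z,p_1,\dots$ between $M(G-v)$ and $M(G-v-z)$ ends at $u$, in an odd position at least $3$. Then $y_{p_1}<x$ by~\eqref{eq:increasing}, and $(z,p_1)$ is selected while $u$ is free. So $m_{G-u-v}(z)<x<y$. By Fact~\ref{fact:stable}, this is impossible for the offer of $v$.

On $\mathcal A$ we therefore have $F=\xi$. The total gain is $1$ if $b>x$ and at least $\frac12$ if $b<x$. By (P3), $D\ge\frac12(x-\ind{b<x})$. Raising $y_z$ preserves $\mathcal A$ by Lemma~\ref{lem:mono}, so $\Pr[b<x\mid\mathcal A]\le x$. Thus $D$ has nonnegative mean on $\mathcal A$.
\end{proof}

\subsection{Lower Bounding the Approximation Ratio}

We now integrate over both ranks, exchanging the roles of $u$ and $v$ when $y_v<y_u$. An endpoint of rank $t$ whose offer has rank $a$ contributes $F$ when the other endpoint has the larger rank. Otherwise it contributes $K$, or $K^*$ if it is fragile. Its offer and its fragility do not depend on the other rank. So its total contribution is
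\[
\Psi(t,a)=\int_t^1F(t,y,a)\,dy+\int_0^tK(x,t,a)\,dx
\]
if it is not fragile. If it is fragile, its contribution is the same expression with $K^*$, which we call $\Psi^*(t,a)$. Let $\delta=[t-\frac7{18}]^+$ and
\[
R(t)=\begin{cases}\frac12-\frac t3+\frac{t^2}2-\frac34\delta&t\le\frac12,\\ (1-t)\psi(t)&t>\frac12.\end{cases}
\]

\begin{lemma}\label{lem:rows}
For $0<t<1$ the following hold.
\begin{itemize}
\item[\textup{(i)}] $\Psi(t,a)\ge R(t)$ for all $a\in[0,1]\cup\{\infty\}$.
\item[\textup{(ii)}] $\Psi^*(t,a)\ge R(t)$ for $a\le1-t$.
\item[\textup{(iii)}] On $(1-t,1]$, the function $\Psi^*(t,\cdot)$ is bounded below by a non-decreasing function whose mean is at least $R(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
On $[0,1]$ the function $\Psi(t,\cdot)$ is continuous, with $\Psi(t,0)=g(t,0)-\int_0^t\xi(x,t)\,dx$ and
\begin{equation}\label{eq:slope}
\frac{\partial\Psi}{\partial a}=\frac{\partial}{\partial a}\big[(1-a)g(t,a)\big]+
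\begin{cases}(\xi+\beta)(a,t)&a<t,\\ 1-\beta(t,a)&a>t.\end{cases}
\end{equation}

\emph{Case 1: $t\le\frac12$.} We have $\phi(t)\ge\frac5{12}+t-\frac32\delta$, and so
\[
\Psi(t,\infty)=\frac7{24}-\frac{5t}6+\frac{t^2}2+\frac{\phi(t)}2\ge R(t).
\]
Next, $\Psi(t,0)=\frac12-\frac t3+\frac{t^2}2=R(t)+\frac34\delta$. For $a<\frac12$ the first term of~\eqref{eq:slope} is $-\frac56-\frac{t-2a}3$, and the second term cancels it. For $a>\frac12$ the slope is the constant $\phi(t)+\frac t6-\frac13>0$. This proves (i).

Since $\int_0^t\beta(x,t)\,dx=\frac t6+\frac{t^2}2$, we have $\Psi^*=\Psi-(\frac t6+\frac{t^2}2)\ind{a>1-t}$, which gives (ii). On $(1-t,1]$ the function $\Psi^*$ is linear and increasing. Its mean exceeds $R(t)$ by
\[
\frac34\delta+\Big(\phi(t)+\frac t6-\frac13\Big)\frac{1-t}2-\frac t6-\frac{t^2}2
\ \ge\ \frac{1+9t-26t^2}{24}+\frac34t\delta
\ \ge\ \frac{(1-2t)(1+4t)}{24}\ \ge\ 0,
\]
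where the second inequality uses $\delta\ge t-\frac7{18}$.

\emph{Case 2: $t>\frac12$.} Here $\Psi(t,\infty)=R(t)$. We have $\int_0^{1/2}\phi=\frac13+\frac1{288}-\frac1{108}<\frac13$, and so
\[
B:=\int_0^t\beta(x,t)\,dx=\frac7{16}-\int_0^{1/2}\phi>\frac1{12}.
\]
As $\psi\le\frac23$, we also have $\int_a^t\psi+R(t)\le\frac23(1-a)$ for $\frac12\le a\le t$. Hence
\[
\Psi(t,0)=\frac23-\int_0^{1/2}\phi-\int_{1/2}^t\psi\ge R(t).
\]
The slope~\eqref{eq:slope} is $\frac a6$ for $a<\frac12$ and $\frac12$ for $a>t$. For $\frac12\le a\le t$,
\[
\Psi(t,a)-R(t)=\frac{1-a}2+B-\int_a^t\psi-R(t)\ge B-\frac{1-a}6>0.
\]
This proves (i). Finally,
\[
\Psi^*(t,a)\ge\frac{1-t}2+\frac{[a-t]^+}2+B\cdot\ind{a\le1-t}.
\]
For $a\le1-t$ the right side is at least $\frac23(1-t)\ge R(t)$. On $(1-t,1]$ it is non-decreasing, with mean $\frac{1-t}2+\frac{(1-t)^2}{4t}=(1-t)\frac{1+t}{4t}\ge R(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unweighted}]
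By (ii) and (iii), the mean of $\Psi^*(t,\cdot)$ on every interval $[L,1]$ is at least $R(t)$. With (i) and Fact~\ref{fact:uniform}, an endpoint of rank $t$ therefore contributes at least $R(t)$ in expectation. Lemmas~\ref{lem:pointwise} and~\ref{lem:fragile} now give
\[
\E[\alpha_u+\alpha_v]\ge2\int_0^1R(t)\,dt
=\Big(\frac{11}{24}-\frac1{108}\Big)+\frac3{50}+\Big(\frac12\ln\frac53-\frac4{25}\Big)
=\frac{377}{1080}+\frac12\ln\frac53 .
\]
The three summands come from $[0,\frac12]$, $[\frac12,\frac35]$ and $[\frac35,1]$. Lemma~\ref{lem:dual} completes the proof.
\end{proof}

\section{Weighted General Graphs}\label{sec:weighted}

\paragraph{Gain Sharing.}
For $t\in[\frac12,1]$ let $h(t)=\min\{\frac35,1-\frac t2\}$. If $p$ is matched to $z$, set $\alpha_p=(\frac12+h(t_p)-h(t_z))w_{pz}$. Since $h\ge\frac12$ and $h(t_z)-\frac12=\min\{\frac1{10},\frac{1-t_z}2\}$, we have
\begin{equation}\label{eq:wgain}
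\alpha_p\ge h(t_p)\,w_{pz}t_z\qquad\text{and}\qquad\alpha_p\ge\big(h(t_p)-\tfrac1{10}\big)w_{pz}.
\end{equation}

Fix an edge $(u,v)$, scale so that $w_{uv}=1$, and write $P=t_u$ and $Q=t_v$. Offers are defined as before, but we now measure them by \emph{value}. If $u$ has the offer $z$, let $a=w_{uz}t_z$. If it also has a backup $z'$ in $G-v$, let $a'=w_{uz'}t_{z'}$. Missing values are $0$, and $a'\le a$. Define $b$ and $b'$ for $v$ in the same way.

\begin{definition}[Secure, Fragile]
Suppose $u$ has the offer $z$. It is \emph{secure} if $a'>w_{uz}/2$, and \emph{fragile} otherwise. The same terms apply to $v$.
\end{definition}

In particular, $b'\ge b/2$ if $v$ is secure. In this section we set
\[
\xi=\min\{h(P),h(Q)\}-\tfrac45\big[\tfrac58-\min\{P,Q\}\big]^+\ \le\ h(P)-\tfrac45\big[\tfrac58-Q\big]^+ .
\]
Let $\Phi_u=0$ unless $u$ is secure, in which case
\[
\Phi_u=\begin{cases}-[\xi-h(P)a]^+&a>Q,\\ (h(P)-\frac1{10})[a-\frac12]^+&a\le Q.\end{cases}
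\]
Define $\Phi_v$ symmetrically.

\begin{lemma}\label{lem:wmain}
For almost all $P,Q$, we have $\E[\alpha_u+\alpha_v-\Phi_u-\Phi_v\mid P,Q]\ge\xi$.
\end{lemma}

The proof runs to the end of Section~\ref{sec:wfragile}. Let $G'$ be $G$ without the edge $(u,v)$. If neither endpoint is matched in $M(G')$, then there are no offers, $(u,v)\in M(G)$, and the inequality holds pointwise. By symmetry, it remains to treat the event that $u$ is the first of the two to be matched in $G'$. Its partner is then its offer $z$, and $M(G')=\{(u,z)\}\cup M(G-u-z)$.

Let $\theta PQ$ be the priority of the edge at $v$ in $M(G-u-z)$, with $\theta=0$ if there is none. Lemma~\ref{lem:path}, applied to $G'$ and $u$, gives $\theta P\ge b'$. Now $\Phi_v>0$ only if $v$ is secure and $b\le P$, and then $b\le\bar b:=P\min\{1,2\theta\}$. Hence
\begin{equation}\label{eq:beta}
\Phi_v\le\beta:=\big(h(Q)-\tfrac1{10}\big)\big[\bar b-\tfrac12\big]^+\le\tfrac P2-\tfrac14 .
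\end{equation}
If $a<Q$, then $(u,v)\in M(G)$ and the total gain is $1$. If $a>Q$, then $M(G)=M(G')$, and~\eqref{eq:wgain} gives
\begin{equation}\label{eq:vgain}
\alpha_v\ge h(Q)\theta P\ge h(Q)\bar b/2\ge\beta .
\end{equation}

\subsection{Secure Case}

If $u$ is secure, the inequality again holds pointwise. When $a>Q$ we have $\alpha_u\ge h(P)a\ge\xi+\Phi_u$, and $\alpha_v\ge\Phi_v$ by~\eqref{eq:vgain}. When $a<Q$,
\[
\Phi_u+\Phi_v\le h(P)(Q-\tfrac12)+h(Q)(P-\tfrac12)\le P+Q-PQ-\xi\le1-\xi .
\]

\subsection{Fragile Case}\label{sec:wfragile}

Suppose $u$ is fragile, so that $\Phi_u=0$. Condition on the vertex $z$ and on all factors except $t_z$. This fixes $w=w_{uz}$, $a'$, $\theta$ and $\beta$. Let $J$ be the set of values of $t_z$ for which $u$ is matched first in $G'$, and to $z$. A value lies in $J$ exactly when the following hold for the run on $G'-z$.
\begin{itemize}
\item When any edge at $z$ preceding $(u,z)$ would be probed, its other endpoint is already matched. This stays true if $t_z$ is lowered, because the edges at $z$ are delayed and keep their relative order.
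\item Both $u$ and $v$ are free when $(u,z)$ would be probed. The first of them is matched at priority $\max\{Pa',\theta PQ\}$, so this says that $wt_z>\max\{a',\theta Q\}$.
\end{itemize}
As $a'\le w/2$, the set $J$ is an interval with left endpoint $\ell=\max\{\frac12,\theta Q/w\}$, and $t_z$ is uniform on it. Let $\pi$ be the conditional probability that $a>Q$. We claim that
\begin{equation}\label{eq:pi}
\pi\le c:=\ell w/Q=\max\{w/(2Q),\,\theta\}.
\end{equation}
This is clear if $\pi=0$ or $c\ge1$. Otherwise $Q/w\in J\subseteq[\ell,2\ell]$, and so $\pi\le(2\ell-Q/w)/\ell=2-1/c\le c$.

Write $h=h(P)$, and note that $P\le2-2h$. Let $Y$ be the conditional mean of $\alpha_u+\alpha_v-\beta$. It suffices to show that $Y\ge h-\frac45[\frac58-Q]^+$. By~\eqref{eq:pi} there are two cases.

\paragraph{When $\theta\ge\pi$.}
If $a>Q$, then $\alpha_u\ge hQ$ and $\alpha_v\ge P\pi/2$. With~\eqref{eq:beta},
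\begin{align*}
Y&\ge\tfrac54-\pi+\pi hQ-\tfrac P2(1-\pi^2)\\
&\ge h-\tfrac45\big[\tfrac58-Q\big]^++\Big(\tfrac14-\big(1-\tfrac{5h}8\big)\pi+(1-h)\pi^2\Big).
\end{align*}
The quadratic in parentheses is nonnegative, because $(1-\frac{5h}8)^2\le1-h$ for $0\le h\le\frac{16}{25}$.

\paragraph{When $w\ge2Q\pi$.}
If $a>Q$, then~\eqref{eq:wgain} gives $\alpha_u\ge\zeta\pi$, where $\zeta=2Q(h-\frac1{10})$. For $\beta=0$ it follows that
\[
Y\ge Y_1:=1-\pi+\zeta\pi^2.
\]
For $\beta>0$ we have $\frac12<\bar b\le P\le2-2h$. So $1-\beta\ge h+\frac14$ by~\eqref{eq:beta}, and
\[
\frac{h(Q)\bar b}2-\beta=\frac{h(Q)(1-\bar b)}2+\frac{\bar b-\frac12}{10}\ge\frac15-\frac{3\bar b}{20}\ge\frac{3h-1}{10}.
\]
Together with~\eqref{eq:vgain}, this gives
\[
Y\ge Y_2:=(1-\pi)\big(h+\tfrac14\big)+\tfrac{3h-1}{10}\,\pi+\zeta\pi^2 .
\]
Both bounds increase with $Q$, so we may assume $Q\le\frac58$. Then $Y_1$, $Y_2$ and the target $h-\frac45(\frac58-Q)$ are affine in $h$ and affine in $Q$. It is enough to check the four corners:
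\[
\begin{array}{c|c|c|c|c}
(h,Q)&\zeta&\text{target}&\min_{\pi\in[0,1]}Y_1&\min_{\pi\in[0,1]}Y_2\\ \hline
(0.5,\,0.5)&0.4&0.4&0.4&0.44375\\
(0.5,\,0.625)&0.5&0.5&0.5&0.505\\
(0.6,\,0.5)&0.5&0.5&0.5&0.55355\\
(0.6,\,0.625)&0.625&0.6&0.6&0.61284
\end{array}
\]
This completes the proof of Lemma~\ref{lem:wmain}.\qed

\subsection{Lower Bounding the Approximation Ratio}

\begin{lemma}\label{lem:wrow}
If all factors other than $Q$ are fixed, then $\int_{1/2}^1\Phi_u\,dQ\ge0$.
\end{lemma}
\begin{proof}
Neither $a$ nor the security of $u$ depends on $Q$. We may assume that $u$ is secure and $\frac12<a<1$, since otherwise $\Phi_u=0$ for almost all $Q$. Put $h=h(P)$, $d=a-\frac12$, $f=1-a$ and $\eta(s)=\frac1{10}[1-8s]^+$. The range $Q\ge a$ contributes $(h-\frac1{10})df$. Substituting $s=Q-\frac12$, the range $Q<a$ contributes at least
\[
-\int_0^d[hf-\eta(s)]^+\,ds=-hdf+\int_0^d\min\{hf,\eta(s)\}\,ds .
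\]
So it suffices to show that $\int_0^d\min\{f/2,\eta(s)\}\,ds\ge df/10$, where $d+f=\frac12$.

If $f\ge\frac15$, the integrand is $\eta$. The integral is then $\frac1{160}$ for $d\ge\frac18$ and at least $\frac d{20}$ for $d<\frac18$. Both values are at least $df/10$. If $f<\frac15$, then $d>\frac18$, and the integral is
\[
\frac f{16}-\frac{5f^2}{32}\ge\frac f{20}-\frac{f^2}{10}=\frac{df}{10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weighted}]
By Lemma~\ref{lem:wrow} and symmetry, $\E[\Phi_u]$ and $\E[\Phi_v]$ are nonnegative. So Lemma~\ref{lem:wmain} gives
\[
\E[\alpha_u+\alpha_v]\ge\E[\xi]
=\frac35-\frac14\int_{3/5}^1(1-s^2)\,ds-\frac25\int_0^{1/4}(2s-s^2)\,ds
=\frac35-\frac{13}{375}-\frac{11}{480}>0.542 .
\]
Lemma~\ref{lem:dual} completes the proof.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that oblivious matching on general graphs admits the ratios $0.604$ without weights and $0.542$ with weights. The natural next target is $1-\frac1e$ for \ranking, and our analysis does not reach it. Beyond that, one would like to know whether \ranking is as good on general graphs as on bipartite ones. An edge-by-edge analysis with a symmetric sharing rule cannot show this, since on a triangle the two ends of an edge gain only $\frac23$ in expectation.

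We also do not know a useful weighted form of the Sweeping Lemma. For \rdo, the ratio on general graphs remains open between $0.531$ and $0.595$.

\begin{thebibliography}{99}\small
\bibitem{ADFS95} J.~Aronson, M.~Dyer, A.~Frieze, S.~Suen. Randomized greedy matching II. \emph{Random Struct.\ Algorithms}, 1995.
\bibitem{CCW18} T.-H.~H.~Chan, F.~Chen, X.~Wu. Analyzing node-weighted oblivious matching problem via continuous LP with jump discontinuity. \emph{ACM Trans.\ Algorithms}, 2018.
\bibitem{CCWZ18} T.-H.~H.~Chan, F.~Chen, X.~Wu, Z.~Zhao. Ranking on arbitrary graphs: Rematch via continuous linear programming. \emph{SIAM J.\ Comput.}, 2018.
\bibitem{CTT12} K.~Costello, P.~Tetali, P.~Tripathi. Stochastic matching with commitment. \emph{ICALP}, 2012.
\bibitem{DRSY26} M.~Derakhshan, M.~Roghani, M.~Saneian, T.~Yu. Improved approximation for Ranking on general graphs. \emph{SODA}, 2026. arXiv:2511.06504.
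\bibitem{DY26} M.~Derakhshan, T.~Yu. A unified framework for analysis of randomized greedy matching algorithms. arXiv:2604.00331, 2026.
\bibitem{DJK13} N.~Devanur, K.~Jain, R.~Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. \emph{SODA}, 2013.
\bibitem{DF91} M.~Dyer, A.~Frieze. Randomized greedy matching. \emph{Random Struct.\ Algorithms}, 1991.
\bibitem{FTWWZ21} H.~Fu, Z.~G.~Tang, H.~Wu, J.~Wu, Q.~Zhang. Random order vertex arrival contention resolution schemes for matching, with applications. \emph{ICALP}, 2021.
\bibitem{GT12} G.~Goel, P.~Tripathi. Matching with our eyes closed. \emph{FOCS}, 2012.
\bibitem{HKTWZZ20} Z.~Huang, N.~Kang, Z.~G.~Tang, X.~Wu, Y.~Zhang, X.~Zhu. Fully online matching. \emph{J.\ ACM}, 2020.
\bibitem{HSWZ25} Z.~Huang, E.~Sun, X.~Wu, J.~Zhao. Edge-weighted matching in the dark. \emph{FOCS}, 2025.
\bibitem{HTWZ19} Z.~Huang, Z.~G.~Tang, X.~Wu, Y.~Zhang. Online vertex-weighted bipartite matching: Beating $1-1/e$ with random arrivals. \emph{ACM Trans.\ Algorithms}, 2019.
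\bibitem{KVV90} R.~Karp, U.~Vazirani, V.~Vazirani. An optimal algorithm for on-line bipartite matching. \emph{STOC}, 1990.
\bibitem{Kurtz70} T.~Kurtz. Solutions of ordinary differential equations as limits of pure jump Markov processes. \emph{J.\ Appl.\ Probab.}, 1970.
\bibitem{MM24} C.~MacRury, W.~Ma. Random-order contention resolution via continuous induction: Tightness for bipartite matching under vertex arrivals. \emph{STOC}, 2024.
\bibitem{MY11} M.~Mahdian, Q.~Yan. Online bipartite matching with random arrivals: An approach based on strongly factor-revealing LPs. \emph{STOC}, 2011.
\bibitem{PT26} B.~Peng, Z.~G.~Tang. Harmonic Ranking for edge-weighted oblivious matching. arXiv:2608.12176, 2026.
\bibitem{TWZ23} Z.~G.~Tang, X.~Wu, Y.~Zhang. Toward a better understanding of randomized greedy matching. \emph{J.\ ACM}, 2023. arXiv:1907.05135.
\end{thebibliography}

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

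\begin{proof}[Proof of Lemma~\ref{lem:path}]
Run the algorithm on $H$ and on $H-p_0$ side by side. We maintain that the two partial matchings differ in a path $p_0,\dots,p_i$, and that the two sets of free vertices differ only in $p_i$. This vertex is free in the first run when $i$ is even, and in the second when $i$ is odd. A probe can succeed in just one run only if it joins $p_i$ to a vertex $p_{i+1}$ that is free in both. Such a probe extends the path and preserves the invariant.

Let $i\ge2$ be even. The run on $H-p_0-p_{i-1}$ agrees with the run on $H-p_0$ until $(p_{i-1},p_i)$ is probed. Just after that probe it has the same free vertices as the run on $H$. So $p_i$ ends with the same partner, or with none, in these two runs.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:stable}]
By induction along the probing order, the greedy matching is the only matching in which every unselected edge meets an earlier selected edge. The edges at each vertex are ordered by the rank of the other endpoint, so this condition says that no edge blocks. \ranking probes pairs lexicographically by smaller rank and then larger rank. This induces the same order at each vertex, and hence the same matching.

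For the second statement, the runs on $H$ and $H-p$ agree while $p$ is free. In the run on $H-p$, a neighbor $d$ is free at the time of $(p,d)$ exactly when $m_{H-p}(d)>y_p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Since $M(H-z-p)=M(H)\setminus\{(p,z)\}$, the criterion is Fact~\ref{fact:stable} applied to $H-z$. After $y_z$ is raised, a blocking edge must contain $p$, the only vertex whose partner became worse. The criterion excludes such an edge. The matching $M(H-z)$ does not depend on $y_z$, so $p$ still has no backup.
\end{proof}

\section{Hardness Results}\label{app:hardness}

The construction couples the four-vertex example of~\cite{TWZ23} with a clique carrying pendant edges, as in~\cite{DF91}.

\begin{proof}[Proof of Theorem~\ref{th:rdo}]
Let $n$ be a multiple of $32$. Take $n$ gadgets, each a triangle $abc$ with a fourth vertex $d$ adjacent to $c$. Add a clique $X$ on $9n/32$ vertices, give each of its vertices a pendant neighbor, and join every $d$ to all of $X$. The graph has a perfect matching of size $73n/32$. The first choice of $a$ and of $b$ is $c$, and the first choice of $c$ is $a$. The vertices $d$ and the vertices of $X$ prefer $X$ to everything else.

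Generate the decision order by independent exponential times of rate $1$. Let $k$ count the free vertices of $X$, and let $l$ count the vertices $d$ that have not acted. While $k\ge2$, the pair $(k,l)$ is a Markov chain with jumps $(-2,0)$, $(-1,0)$ and $(-1,-1)$, at rates $k$, $k$ and $l$ respectively.

By Kurtz's theorem~\cite{Kurtz70}, a chain with finitely many jump types and linear rates, scaled by $1/n$, converges in probability to the solution of its drift equation, uniformly on bounded time intervals. Here the limit is $\bar l(\tau)=e^{-\tau}$ and $\bar k'=-3\bar k-\bar l$ with $\bar k(0)=\frac9{32}$, that is,
\[
\bar k(\tau)=\tfrac{25}{32}e^{-3\tau}-\tfrac12e^{-\tau}.
\]
This function crosses zero at the time $T$ with $e^{-T}=\frac45$, so $X$ is exhausted at time $T+o(1)$. The number of selected edges inside $X$, divided by $n$, tends to $\int_0^T\bar k=\frac13(\frac9{32}-\frac15)=\frac{13}{480}$. Hence the expected number of selected edges that meet $X$ is $(\frac9{32}-\frac{13}{480})n+o(n)=\frac{61}{240}n+o(n)$.

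A gadget contains two selected edges only if $d$ picks $c$. For this, $d$ must act before $a,b,c$ and after $X$ is exhausted. That has probability $\frac14e^{-4T}+o(1)=\frac{64}{625}+o(1)$. Letting $n\to\infty$, the ratio of \rdo is at most
\[
\frac{32}{73}\Big(\frac{61}{240}+1+\frac{64}{625}\Big)<0.595 .\qedhere
\]
\end{proof}

\end{document}
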